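\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\epsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cX}{\mathcal X}
\newcommand{\cB}{\mathcal B}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}
\title[Stable states with prescribed vorticity]{Local minimizers of the $2$d Ginzburg--Landau functional in the full range of vorticities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A superconductor $\Omega\subset\R^2$ in an applied field $H$ is expected to have stable states with any number of vortices up to about $H|\Omega|/2\pi$, for all fields below the superheating order $1/\ep$. Contreras and Jerrard proved this for $H\lesssim\ep^{-1/12}$, and obtained part of the range for $H\lesssim \ep^{-1/4}$.

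We prove that the Ginzburg--Landau functional has a local minimizer with exactly $N$ vortices whenever
\[
K\sqrt H\le H|\Omega|-2\pi N\le k/\ep ,
\]
where $K,k>0$ depend only on $\Omega$. This contains the conjectured range and continues to fields of order $\ep^{-2}$. The vortices have degree one and are separated at the scale $H^{-1/2}$. Among solutions with these properties, the extreme values of $N$ are determined up to the constants. The proof moves one vortex at a time and needs no expansion of the total energy.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $\Omega\subset\R^2$ is smooth, bounded and simply connected. For $\ep>0$ and an applied field $H=h_{ex}>0$, the Ginzburg--Landau energy of $(u,A)\in H^1(\Omega;\mathbb C)\times H^1(\Omega;\R^2)$ is
\[
GL_\ep(u,A)=\frac12\int_\Omega|\nabla_Au|^2+(\curl A-H)^2+\frac{(1-|u|^2)^2}{2\ep^2},\qquad \nabla_A=\nabla-iA .
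\]
A global minimizer selects its own number of vortices; see \cite{SS,SS2}. Other numbers can be metastable, because a surface barrier opposes both the entry and the exit of vortices \cite{BL}. The problem is to decide which numbers occur.

The vortex-free state stays stable far above the first critical field \cite{Se,BCM}; a recent three-dimensional result with pinning is \cite{Ro}. Serfaty \cite{Se} constructed stable branches with a bounded number $N$ of vortices. Sandier and Serfaty \cite[Ch.~11]{SS} allowed $N\ll|\log\ep|^{1/2}$, and Contreras and Serfaty \cite{CS} reached $N\sim|\log\ep|$ in convex domains. The strongest result known to us is that of Contreras and Jerrard \cite{CJ}, which covers
\begin{equation}\label{CJrange}
K_1\le H\le k_1\ep^{-1/4},\qquad 1\le N\le\min\Big\{\frac H{2\pi}\big(|\Omega|-H^{-1/4}\big),\ k_2\ep^{-1/10}H^{-1/5}\Big\}.
\end{equation}
The conjecture, as formulated in \cite[\S2.1]{CJ}, asks for such local minimizers for all $K_1\le H\ll1/\ep$, with the second term in the minimum removed.

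These constructions rest on expansions of the total energy. In \cite{CJ} the error must be smaller than a fixed constant, and this limits $N$ and $H$. Here we assume only that $N\ge1$ is an integer and
\begin{equation}\label{range}
K\sqrt H\le D\le \frac k\ep,\qquad\text{where } D:=H|\Omega|-2\pi N .
\end{equation}
The argument has three new elements.
\begin{enumerate}
\item We minimize a modified energy in which vortices may overlap or be withdrawn, and in which each core contributes a bounded correction to a London-type energy. This energy can be controlled before the currents are known to be subcritical.
\item We compare the minimizer only with configurations in which one vortex is moved, removed or added. The errors do not accumulate with $N$. For point charges this idea is due to Lieb; see \cite{RNS} and its quantitative form in \cite{CJ}. We apply it to the nonlinear problem itself.
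\item These comparisons give a growth estimate for the field around each vortex, valid at all scales between $\ep$ and $1$. From it we deduce that none of the modifications is active.
\end{enumerate}

\subsection{Main results}
Write $\ell=H^{-1/2}$ and $d(x)=\dist(x,\partial\Omega)$. Local minimality refers to the $H^1\times H^1$ topology.

\begin{theorem}\label{T1}
There are $K,k,c,C>0$, depending only on $\Omega$, such that if \eqref{range} holds, then $GL_\ep$ has a smooth local minimizer $(u,A)$ with exactly $N$ zeros $z_1,\dots,z_N$. Each zero is nondegenerate and has degree $+1$. Moreover
\[
|z_i-z_j|\ge c\ell\ \ (i\ne j),\qquad d(z_i)\ge\ell,\qquad |u|\ge\tfrac12\ \text{ outside }\textstyle\bigcup_iB(z_i,C\ep).
\]
\end{theorem}

For $H\le k/(|\Omega|\ep)$ the theorem gives every $N$ with
\[
1\le N\le \frac H{2\pi}\big(|\Omega|-KH^{-1/2}\big).
\]
This proves the conjectured existence statement, with $H^{-1/4}$ improved to $KH^{-1/2}$. For larger fields, up to a fixed multiple of $\ep^{-2}$, it gives of order $1/\ep$ stable states with different numbers of vortices. The next result shows that neither end of the range can be moved, except by changing the constants.

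\begin{theorem}\label{T2}
Given $c_0\in(0,1)$ and $R_0\ge1$, there is $C$ with the following property. Let $C\le H\le 1/(C\ep^2)$ and let $(u,A)$ be any critical point of $GL_\ep$. Suppose that $z_1,\dots,z_N\in\Omega$ are at distance at least $c_0\ell$ from each other and from $\partial\Omega$, that $|u|\ge\frac12$ outside the discs $B(z_i,R_0\ep)$, and that $u$ has degree one around each disc. Then
\[
-C\sqrt H\le H|\Omega|-2\pi N\le C/\ep .
\]
\end{theorem}

In this class of solutions the largest number of vortices is therefore $H|\Omega|/2\pi+O(\sqrt H)$. We do not find the best constants. In particular we do not decide existence in the band $|D|\le C\sqrt H$, which contains the value $N=H|\Omega|/2\pi$ itself. Nor do we identify the vortex positions through a renormalized energy, as \cite{CJ} does in the range \eqref{CJrange}.

Section \ref{S2} defines the modified problem and deduces Theorem \ref{T1} from two propositions. Section \ref{S3} contains the comparison argument and the growth estimate. The propositions are proved in Sections \ref{S4} and \ref{S5}, and Theorem \ref{T2} in Section \ref{S6}.

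\section{Proof of Theorem \ref{T1}}\label{S2}

By \eqref{range}, $\ell\le|\Omega|/K$, $\ep/\ell\le k/K$ and $\ep D\le k$. So we may assume that these three quantities are as small as we wish. The constants in the estimates never depend on $K$ or $k$. We write $V^\perp=(-V_2,V_1)$ and $\Omega_\ell=\{x\in\Omega:d(x)\ge\ell\}$.

Besides standard linear elliptic theory \cite{GT,Me,LSW}, we use one result. Let $U=f(r)e^{i\theta}$ be the degree one solution of $-\Delta U=U(1-|U|^2)$ in $\R^2$; here $f$ increases from $0$ to $1$ and $f'(0)>0$. Set $E(v;B)=\int_B\frac12|\nabla v|^2+\frac14(1-|v|^2)^2$.

\smallskip\noindent
{\bf Classification} (Mironescu \cite{Mi}, Sandier \cite{Sa}). \emph{The nonconstant maps on $\R^2$ that minimize $E$ on every disc, for their own boundary values, are exactly the maps $e^{ic}U(\cdot-z)$ and their conjugates.}

\subsection{Ingredients in the proof}

\subsubsection{The modified problem}
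Let $\eta\in(0,\frac1{10})$ be a small constant, fixed in Section \ref{S3}. Choose $R\ge1$ with $f(R)>1-\eta/2$, and put
\[
\sigma=R\ep,\qquad \alpha=\tfrac1{10},\qquad s_0=\ell(\ep/\ell)^\alpha,\qquad\text{so that }\sigma\ll s_0\ll\ell .
\]
For a point $b$, with polar coordinates $(r,\theta)$ about $b$, let
\[
B_b=B(b,\sigma),\qquad X_b=\min\{1,r^2/\sigma^2\}\nabla\theta,\qquad \mu_b=\curl X_b=2\sigma^{-2}\mathbf 1_{B_b}.
\]
A \emph{state} consists of
\begin{itemize}
\item points $a_1,\dots,a_n\in\Omega_\ell$, called vortices, where $0\le n\le N$;
\item a function $\rho\in H^1(\Omega)$ with $1-\eta\le\rho\le1$;
\item a field $Q\in L^2(\Omega;\R^2)$ with $\curl Q\in L^2(\Omega)$.
\end{itemize}
The discs $B_i=B_{a_i}$ are the \emph{cores}. Outside them, $(\rho,Q)$ stands for $(|u|,\nabla\arg u-A)$. We set
\[
\mu=\sum_i\mu_{a_i},\qquad h=\mu-\curl Q,\qquad w=H-h,
\]
\[
e(\rho,Q)=\frac{|\nabla\rho|^2+\rho^2|Q|^2}2+\frac{(1-\rho^2)^2}{4\ep^2},\qquad
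e_{GL}(u,A)=\frac{|\nabla_Au|^2}2+\frac{(1-|u|^2)^2}{4\ep^2}.
\]
The true energy of a core and its truncated correction are
\begin{align*}
I_b&=\min\Big\{\int_{B_b}e_{GL}(v,X_b-Q):\ v\in H^1(B_b),\ |v|\le1,\ v=\rho e^{i\theta}\text{ on }\partial B_b\Big\},\\
\gamma_b&=\max\Big\{I_b-\int_{B_b}e(\rho,Q),\ \min\{t_b-\Lambda,\Lambda\}\Big\},\qquad t_b^2=\int_{B_b}|\nabla\rho|^2+|Q|^2,
\end{align*}
where $\Lambda=\Lambda(\eta)$ is large. Call $a_i$ \emph{isolated} if $|a_i-a_j|\ge s_0$ for all $j\ne i$. Put $\gamma_i=\gamma_{a_i}$ if $a_i$ is isolated, and $\gamma_i=\Lambda$ otherwise. The modified energy is
\[
\cE=\int_\Omega\Big(e(\rho,Q)+\frac{w^2}2\Big)+\sum_{i=1}^n\gamma_i+\pi(N-n)\log\frac\ell\ep .
\]
The last term is the price for withdrawing $N-n$ vortices.

A pair $(u,A)$ with $|u|\le1$ is \emph{tame at $b$} if, on the annulus $2B_b\setminus B_b$, we have $|u|\ge1-\eta$ and $u$ has degree one, and if
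\[
\|\nabla_Au\|_{L^2(2B_b)}+\sigma\|\curl A\|_{L^2(2B_b)}<1+\|\nabla U\|_{L^2(B(0,2R))}.
\]

\begin{lemma}\label{Lmod}
For $\Lambda$ large enough, the following hold.

\emph{(i)} $|\gamma_b|\le\Lambda$, and $\gamma_b$ is Lipschitz in $Q\in L^2(B_b)$ with a constant depending only on $\eta$. The energy $\cE$ attains its minimum.

\emph{(ii)} To a state whose vortices are all isolated there corresponds a pair $(u,A)$ in the Coulomb gauge, with $|u|\le1$ and $\curl A=h$. It satisfies $(|u|,\nabla\arg u-A)=(\rho,Q)$ outside the cores, and $\int_{B_i}e_{GL}(u,A)\le\int_{B_i}e(\rho,Q)+\gamma_i$.

\emph{(iii)} If $(u,A)$ is tame at $b$, then $(|u|,\nabla\arg u-A)$ extends from $2B_b\setminus B_b$ to an admissible $(\rho,Q)$ on $2B_b$, with $\curl Q=\mu_b-\curl A$ and $\int_{B_b}e(\rho,Q)+\gamma_b\le\int_{B_b}e_{GL}(u,A)$.
\end{lemma}

From now on we fix a state that minimizes $\cE$.

\subsubsection{Separation and confinement}
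\begin{prop}\label{Psep}
We have $n=N$, $d(a_i)\ge2\ell$, and $|a_i-a_j|\ge c\ell$ for $i\ne j$.
\end{prop}

All vortices are then isolated. Let $(u,A)$ be the pair given by Lemma \ref{Lmod}(ii). It satisfies $GL_\ep(u,A)\le\min\cE$.

\subsubsection{Structure of the cores}
\begin{prop}\label{Pcore}
There are points $b_i$ with $|b_i-a_i|\le\sigma$ such that $(u,A)$ is tame at each $b_i$, and $|u|\ge1-\eta/2$ outside $\bigcup_iB_{b_i}$. In each $B_{b_i}$ the map $u$ has exactly one zero, which is nondegenerate and has degree one.
\end{prop}

\subsection{Proof of Theorem \ref{T1}}
Let $(u',A')$ be close to $(u,A)$ in $(H^1\cap L^\infty)\times H^1$. Replacing $u'$ by $u'/\max\{1,|u'|\}$ does not raise the energy. The resulting pair is tame at every $b_i$ and has modulus at least $1-\eta$ outside the discs $B_{b_i}$. The $b_i$ are isolated and lie in $\Omega_\ell$. So Lemma \ref{Lmod}(iii) turns the pair into a state, and
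\[
GL_\ep(u',A')\ge\min\cE\ge GL_\ep(u,A).
\]
In particular $(u,A)$ solves the Ginzburg--Landau equations and is smooth.

To pass to the $H^1$ topology we follow Brezis and Nirenberg \cite{BN}. Suppose $(u_j,A_j)\to(u,A)$ in $H^1\times H^1$ with strictly smaller energy. We may take $A_j$ in the Coulomb gauge. Let $v_j$ minimize $GL_\ep(\cdot,A_j)$ subject to $\|v-u\|_2\le\|u_j-u\|_2+1/j$. By truncation we may assume $|v_j|\le1$. Then
\[
-\Delta(v_j-u)+\kappa_j(v_j-u)=f_j,\qquad \partial_\nu(v_j-u)=0\ \text{ on }\partial\Omega,
\]
with $\kappa_j\ge0$ and $f_j$ bounded in $L^{3/2}$. Since $\kappa_j\|v_j-u\|_{3/2}\le\|f_j\|_{3/2}$, the sequence $v_j$ is bounded in $W^{2,3/2}$. Hence $v_j\to u$ in $H^1\cap L^\infty$. But $GL_\ep(v_j,A_j)<GL_\ep(u,A)$, contradicting the previous paragraph.

The assertions about the zeros follow from the two propositions. \qed

\section{Moving one vortex}\label{S3}

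Up to the end of the proof of Lemma \ref{Lgrowth}, constants $C$ depend only on $\Omega$, and constants $C_\eta$ also on $\eta$.

\subsection{Proof of Lemma \ref{Lmod}}
(i) Test $I_b$ with $v=\rho\chi e^{i\theta}$, where $\chi=r/\sigma$. By convexity,
\[
\chi^2|Q+(1-\chi^2)\nabla\theta|^2\le|Q|^2+\sigma^{-2}.
\]
Integrating $\nabla\rho^2\cdot\nabla\chi^2$ by parts gives $\int_{B_b}|\nabla(\rho\chi)|^2\le\int_{B_b}|\nabla\rho|^2+3\pi$. Hence $I_b-\int_{B_b}e\le2\pi+\pi R^2/4\le\Lambda$. It follows that $|\gamma_b|\le\Lambda$, and that $\gamma_b=\Lambda$ when $t_b\ge2\Lambda$. The square roots of $I_b$ and $\int_{B_b}e$ are $1$-Lipschitz in $Q$, and bounded when $t_b\le3\Lambda$. This gives the Lipschitz bound.

The quantity $\int_{B_b}e+\gamma_b$ is built by maxima and minima from $I_b$, $\int_{B_b}e+t_b-\Lambda$ and $\int_{B_b}e+\Lambda$. Each is lower semicontinuous when $b$ converges and $(\rho,Q)$ converges weakly. Being isolated is a closed condition, and $\gamma_b\le\Lambda$. So the direct method applies.

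(ii) Let $\theta_j$ be the angle about $a_j$ and let $v_i$ attain $I_{a_i}$. Take $A=\sum_jX_{a_j}-Q$. Take $u=\rho\prod_je^{i\theta_j}$ outside the cores and $u=v_i\prod_{j\ne i}e^{i\theta_j}$ in $B_i$. Then pass to the Coulomb gauge, in which $A\in H^1$.

(iii) Choose a gauge with $\|A\|_{L^2(2B_b)}\le C\sigma\|\curl A\|_{L^2(2B_b)}$. Write $u=|u|e^{i(\theta+\phi)}$ on the annulus, and extend $\phi$ to $B_b$ with comparable Dirichlet integral. Put $\rho=\max\{|u|,1-\eta\}$ and $Q=X_b+\nabla\phi-A$. Then $t_b\le t_*$, where $t_*$ depends only on $R$. Testing with $ue^{-i\phi}$ gives $I_b\le\int_{B_b}e_{GL}(u,A)$. Finally, if $\Lambda\ge t_*+t_*^2/2+\pi R^2/4$, then $\gamma_b=I_b-\int_{B_b}e$. \qed

\subsection{The comparison inequalities}
We vary $Q$ and use Lemma \ref{Lmod}(i). For all $Y\in L^2$ with $\curl Y\in L^2$,
\[
\Big|\int_\Omega\rho^2Q\cdot Y+w\curl Y\Big|\le C_\eta\sum_{a_i\text{ isolated}}\|Y\|_{L^2(B_i)} .
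\]
By the Hahn--Banach theorem, $w\in H^1_0(\Omega)$ and, with $\beta=\rho^{-2}$,
\begin{equation}\label{eq}
Q=(\beta\nabla w+F)^\perp,\qquad -\dv(\beta\nabla w+F)=h-\mu .
\end{equation}
Here $F$ is supported in the isolated cores, and $\|F\|_{L^2(B_i)}\le C_\eta$. Extend $w$ by zero to $\R^2$, and put
\[
\bar w(b)=\fint_{B_b}w,\qquad\lambda_i=\bar w(a_i),\qquad L(s)=\log\Big(2+\frac s\ep\Big)+\log\Big(1+\frac s\ell\Big).
\]
Note that $L(s)\le2\log(2+s/\ep)$ and $L(s)\le\log(\ell/\ep)+2\log(1+s/\ell)$.

\begin{lemma}\label{Lmove}
For all $i\le n$ and $b\in\Omega_\ell$,
\begin{align}
\bar w(b)&\le\lambda_i+L\big(\min\{|b-a_i|,\ d(b)+d(a_i)\}\big)+C_\eta,\label{M1}\\
\lambda_i&\ge-L(d(a_i))-C_\eta,\label{M2}\\
\bar w(b)&\le\log(1+d(b)/\ell)+C_\eta\qquad\text{if }n<N.\label{M3}
\end{align}
\end{lemma}

\begin{proof}
We move $a_i$ to $b$, remove $a_i$, or add $b$. Accordingly $\mu$ changes by $\nu=\mu_b-\mu_{a_i}$, $-\mu_{a_i}$ or $\mu_b$. Let $Y_0=\nabla^\perp\varphi$, where $\varphi\in H^1_0(\Omega)$ and $\Delta\varphi=\nu$. The usual bounds on the Dirichlet Green function give $|Y_0|\le C/\sigma$ and
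\[
\|\mu_b\|_{\dot H^{-1}}^2\le2\pi\log(d(b)/\ep)+C .
\]
Since the Green function is positive, $\|\mu_b-\mu_{a_i}\|^2_{\dot H^{-1}}\le\|\mu_b\|^2_{\dot H^{-1}}+\|\mu_{a_i}\|^2_{\dot H^{-1}}$. Comparison with the whole plane gives
\[
\|\mu_b-\mu_{a_i}\|_{\dot H^{-1}}^2\le4\pi\log(2+|b-a_i|/\ep)+C .
\]

Call an isolated vortex \emph{exceptional} if it is $a_i$ or lies within $s_0$ of $b$. There are at most $C$ of these. For every other isolated $a_j$, the field $Y_0$ is the gradient of a harmonic function $\varphi_j$ in $B(a_j,s_0/2)$, and these discs are disjoint. Normalize $\varphi_j(a_j)=0$. Let $\chi_j$ be a cutoff between $B_j$ and $2B_j$, and set
\[
Y=Y_0-\sum_j\nabla(\chi_j\varphi_j).
\]
Then $\curl Y=\nu$, and $Y$ vanishes on the nonexceptional isolated cores. By the mean value inequality,
\[
\|Y\|_2^2\le(1+C\sigma^2/s_0^2)\|Y_0\|_2^2\le(1+C_\eta\ep/\ell)\|\nu\|^2_{\dot H^{-1}} .
\]

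Replace $Q$ by $Q+Y$ and keep $\rho$. Then $w$ does not change, and $\sum\gamma_j$ increases by at most $C\Lambda$. By \eqref{eq}, $\int\rho^2Q\cdot Y\le-\int w\nu+C_\eta$. Minimality gives
\[
\int w\nu\le\tfrac12(1+C_\eta\ep/\ell)\|\nu\|^2_{\dot H^{-1}}+C_\eta+\pi(n-n')\log(\ell/\ep),
\]
where $n'$ is the new number of vortices. Since $(1+C_\eta\ep/\ell)\log(2+s/\ep)\le L(s)+1$, the three inequalities follow.
\end{proof}

\subsection{The growth estimate}
Let $\Phi(x,r)=\|\nabla w\|_{L^2(B(x,r))}$, and define
\[
\omega(r)=\Big(\frac r\ep\Big)^\alpha+\Big(\frac\ell\ep\Big)^\alpha\Big(\frac r\ell\Big)^{3/2}+\Big(\frac r\ell\Big)^2,\qquad S_0=\ell\Big(\frac\ell\ep\Big)^{2\alpha}.
\]
The function $\omega(r)/r^\alpha$ increases and $\omega(r)/r^2$ decreases. For $r\ge\ep$,
\begin{equation}\label{om}
\begin{gathered}
\omega(r)\le3(r/\ep)^\alpha\ \text{ if }r\le\ell,\qquad \omega(r)\le3Hr^2\ \text{ if }r\ge S_0,\\
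1+r/s_0+(1+r/\ell)^{1/2}\log(2+r/\ep)\le C\omega(r).
\end{gathered}
\end{equation}
A disc of radius $r$ meets at most $C(1+r/s_0)^2$ isolated cores. Hence $\|F\|_{L^2(B(x,r))}\le C_\eta\omega(r)$. Testing \eqref{eq} with $w$, and using \eqref{M2} and $n\le CH$, we get
\begin{equation}\label{glob}
\|w\|_{H^1}^2\le C_\eta\big(H^2+H\log(1/\ep)\big)\le C_\eta\,\omega(1)^2 .
\end{equation}

\begin{lemma}\label{Lgrowth}
For every sufficiently small $\eta$, if $\ell$ and $\ep/\ell$ are small enough, then $\Phi(a_i,r)\le C_\eta\omega(r)$ for all $i$ and all $r\ge\sigma$.
\end{lemma}

\begin{proof}
Let $\Theta$ be the maximum of $\Phi(a_i,r)/\omega(r)$ over $i$ and $r\ge\sigma$. If the lemma fails, there is a sequence of minimizers along which $\eta$, $\ell$ and $\sigma/s_0$ tend to $0$, and $C_\eta\Theta^{-1/2}\to0$ for each constant $C_\eta$ appearing below. We pass to subsequences freely. Let the maximum be attained at $a=a_i$ and $r$, and put $P=\Phi(a,r)=\Theta\omega(r)$. By \eqref{glob}, $r\to0$.

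\emph{Step 1. Blow-up.} Let $v(y)=(\lambda_i-w(a+ry))/P$, which has mean zero on $B(0,\sigma/r)$. Poincar\'e's inequality, summed over dyadic scales, gives
\begin{equation}\label{vb}
\|\nabla v\|_{L^2(B(0,s))}+\Big(\fint_{B(0,s)}v^2\Big)^{1/2}\le C\,\frac{\omega(sr)}{\omega(r)}\qquad(s\ge\sigma/r).
\end{equation}
So $v\rightharpoonup v_\infty$ in $H^1_{loc}(\R^2)$. The rescaled domains converge to a plane or half-plane $\Omega_\infty$, and $\sigma/r\to\tau\in[0,1]$.

By \eqref{glob}, $\Phi(a,s)\le C_\eta(\Theta\omega(s)\omega(1))^{1/2}$ for $s\ge\sigma$. Summing over dyadic $s\le1$ gives
\begin{equation}\label{lam}
|\lambda_i|\le C_\eta\Theta^{1/2}\omega(1).
\end{equation}
Since $r^2\omega(1)\le\omega(r)$, it follows that
\[
r^2h(a+r\,\cdot)/P=r^2(H-\lambda_i)/P+r^2v\to0\quad\text{in }L^2_{loc}.
\]
The contribution of $F$ also vanishes, and $\beta\to1$ uniformly. Therefore $-\Delta v_\infty=\mu_\infty\ge0$ in $\Omega_\infty$, where $\mu_\infty$ is the limit of the rescaled measures $\mu/P$.

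Let $\bar v_\infty$ be the average of $v_\infty$ over discs of radius $\tau$, with $\bar v_\infty=v_\infty$ if $\tau=0$. By \eqref{M1}, $\bar v_\infty\ge0$ on the limit of the rescaled sets $\Omega_\ell$. By \eqref{M2}, $v_\infty$ is a nonnegative constant outside $\Omega_\infty$.

\emph{Step 2. The limit vanishes.} Suppose first that $r/\ell\to0$. Then $\Omega_\infty=\R^2$. The function $\bar v_\infty$ is superharmonic and nonnegative on a half-plane, and by \eqref{vb} its averages grow at most like $s^\alpha$. By the Phragm\'en--Lindel\"of principle it is nonnegative on $\R^2$, and hence constant. So $\mu_\infty=0$, and $v_\infty=\bar v_\infty$ is constant. The constant is zero, by the mean zero condition if $\tau>0$ and by \eqref{vb} if $\tau=0$.

Suppose next that $r/\ell$ is bounded below, so that $\tau=0$. Then $v_\infty\ge0$ except possibly in a strip of finite width along $\partial\Omega_\infty$. As $v_\infty$ grows polynomially, the Phragm\'en--Lindel\"of principle gives $v_\infty\ge0$ there too. By \eqref{vb}, the averages of $v_\infty$ on $B(0,s)$ tend to zero with $s$. If $0\in\Omega_\infty$, the strong minimum principle gives $v_\infty=0$. If $0\in\partial\Omega_\infty$, then $r/\ell\to\infty$, because $d(a)\ge\ell$. In that case \eqref{vb} bounds these averages by $Cs^{3/2}$, and Hopf's lemma gives $v_\infty=0$.

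\emph{Step 3. Contradiction.} Let $\lambda=\lambda_i$ if $B(a,2r)\subset\Omega$, and $\lambda=0$ otherwise. In the second case $\lambda_i=o(P)$ by Step 2. So $\zeta=\lambda-w$ satisfies $\|\zeta\|_{L^2(B(a,2r))}=o(rP)$. Test \eqref{eq} with $\chi^2\zeta$, where $\chi$ is a cutoff between $B(a,r)$ and $B(a,2r)$. This gives
\[
P^2\le\int\chi^2\zeta\mu+o(P^2).
\]
Let $m$ be the number of cores meeting $B(a,2r)$. Test \eqref{eq} with $\min\{1,2d/\ell\}$ times a cutoff between $B(a,4r)$ and $B(a,5r)$. This gives $m\le C(1+r/\ell)^{1/2}P$. If $\tau>0$, we even have $m=o(P)$, since $\mu_\infty=0$.

For each of these cores, $\lambda-\lambda_j\le C_\eta\log(2+r/\ep)$ by \eqref{M1} or \eqref{M2}. Since $\lambda_j-w$ has mean zero on $B_j$,
\[
\int\chi^2(\lambda_j-w)\mu_{a_j}\le C\frac\sigma r\,\Phi(a_j,\sigma)\le C\frac\sigma rP .
\]
Thus
\[
\int\chi^2\zeta\mu\le C_\eta m\log(2+r/\ep)+Cm\frac\sigma rP .
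\]
The first term is $o(P^2)$ by \eqref{om}. So is the second, because either $m=o(P)$ or $(1+r/\ell)^{1/2}\sigma/r\to0$. This is a contradiction.
\end{proof}

We now fix $\eta$ small enough for Lemma \ref{Lgrowth} and for Lemma \ref{Lreg} below. From here on, constants may depend on $\eta$. With $Z=(\beta-1)\nabla w+F$, equation \eqref{eq} reads
\begin{equation}\label{eqZ}
-\Delta w+w=H-\mu+\dv Z .
\end{equation}

\begin{lemma}\label{Lloc}
We have $|\lambda_j|\le C\omega(1)$. If $B=B(x,r)$ with $r\ge\max\{\sigma,|x-a_j|\}$, then
\begin{gather*}
\Phi(x,r)+\Big(\fint_B|w-\lambda_j|^4\Big)^{1/4}\le C\omega(r),\qquad\|w-\bar w\|_{L^2(B)}\le C\ep\,\omega(r),\\
\int_{B\cap\Omega}|\nabla\rho|^2+|Q|^2+\frac{(1-\rho)^2}{\ep^2}\le C\omega(r)^2,\qquad\int_{B\cap\Omega}|Z|\le C\ep\,\omega(r)^2 .
\end{gather*}
\end{lemma}

\begin{proof}
The bounds on $\lambda_j$, $w$ and $Q$ follow from Lemma \ref{Lgrowth}, \eqref{lam}, \eqref{eq} and Poincar\'e's inequality. Next compare $\rho$ with $\rho'=\rho+\chi^2(1-\rho)$, where $\chi$ is a cutoff between $B$ and $2B$. By convexity,
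\[
|\nabla\rho'|^2\le(1-\chi^2)|\nabla\rho|^2+4|\nabla\chi|^2 .
\]
The potential term does not increase, and it becomes zero on $B$. The remaining terms increase by at most $\int_{2B\cap\Omega}|Q|^2+C(1+r/s_0)^2$. This proves the bound on $\rho$. The bound on $Z$ follows from the Cauchy--Schwarz inequality and from $\|F\|_{L^1(B_i)}\le C\ep$.
\end{proof}

\section{Separation and confinement}\label{S4}

Let $p=\ell^{-2}\mathbf 1_{\Omega_\ell}$. After rescaling by $\ell$, the Dirichlet operator $-\Delta+1+p$ has a bounded potential. It is uniformly coercive, by Poincar\'e's inequality in the strip $\Omega\setminus\Omega_\ell$. Its Green function therefore decays exponentially at the scale $\ell$.

Fix $i$. Let $g\in H^1_0(\Omega)$ solve $(-\Delta+1+p)g=\mu_{a_i}/2\pi$, and write $r=|x-a_i|$. Local elliptic estimates give
\begin{equation}\label{g}
\begin{gathered}
0\le g\le Ce^{-cr/\ell}\log\Big(2+\frac\ell r\Big),\qquad|\nabla g|\le\frac{Ce^{-cr/\ell}}{r+\sigma},\\
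2\pi g\ge\log\frac\ell{r+\sigma}-C .
\end{gathered}
\end{equation}
Let $\psi$ solve $(-\Delta+1+p)\psi=1$ with $\psi=1$ on $\partial\Omega$. The maximum principle and Harnack's inequality give $\psi>0$ and
\begin{equation}\label{psi}
\psi+\ell|\nabla\psi|\le C(\ell^2+e^{-cd/\ell}),\qquad\psi\ge c\ \text{ on }\{d\le3\ell\}.
\end{equation}
Since $(-\Delta+1+p)(1-\psi)=p$, we have $q:=1-\int pg=\fint_{B_i}\psi$.

\subsection{Separation}
\begin{lemma}\label{Lsep}
We have $|a_i-a_j|\ge c\ell$ for $i\ne j$. If $d(a_i)\le2\ell$, then $\lambda_i+\log(\ell/\ep)\le C$.
\end{lemma}

\begin{proof}
Testing \eqref{eqZ} with $g$ gives
\[
\lambda_i+\int g\mu=\int pg\,w+H\int g-\int Z\cdot\nabla g .
\]
Here $H\int g\le C$. By Lemma \ref{Lloc}, \eqref{om} and \eqref{g},
\[
\int|Z||\nabla g|\le C\sum_{s\in\{\sigma,2\sigma,4\sigma,\dots\}}e^{-cs/\ell}\,\frac\ep s\,\omega(s)^2\le C,\qquad\int pg|w-\bar w|\le C\frac\ep\ell\,\omega(\ell)\le C .
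\]
Put $X=\lambda_i+\log(\ell/\ep)$. By \eqref{M1}, $\bar w\le X+C+2\log(1+r/\ell)$ on $\Omega_\ell$. Hence $\int pg\bar w\le(1-q)X+C$. By \eqref{g}, $\int g\mu_{a_i}\ge\log(\ell/\ep)-C$. Altogether,
\[
qX+\sum_{j\ne i}\int g\mu_{a_j}\le C .
\]
By \eqref{M2}, $X\ge-C-2\log(1+d(a_i)/\ell)$, so $qX\ge-C$ by \eqref{psi}. Thus $\int g\mu_{a_j}\le C$ for $j\ne i$, and \eqref{g} gives $|a_i-a_j|+2\sigma\ge c\ell$. If $d(a_i)\le2\ell$, then $q\ge c$, and so $X\le C$.
\end{proof}

\subsection{The size of vortex-free regions}
First we check that $n\ge1$. If $n=0$, then
\[
H\int w=\max_{\phi\in H^1_0}\int\big(2H\phi-\beta|\nabla\phi|^2-\phi^2\big)\ge cH^2,\qquad\|w\|_{H^1}\le CH .
\]
On the other hand, \eqref{M3} gives $\int w\le\int_{\Omega_\ell}\bar w+C\ell H\le C\log H+C\ell H$. This is impossible for large $H$. So we can define
\[
S=\max_{x\in\overline\Omega}\min_j|x-a_j| .
\]

\begin{lemma}\label{Lhole}
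There are constants $\vartheta,T,T_0>0$ such that, if $S\ge T_0S_0$, then

\emph{(a)} $\bar w(b)>\vartheta HS^2$ for some $b\in\Omega_\ell$ with $d(b)\le(T+1)S$;

\emph{(b)} $HS\le C\big(H|\Omega|-2\pi n+\log(1/\ep)\big)$.
\end{lemma}

\begin{proof}
Put $P=HS^2$. Take $T\ge2$, and $\vartheta$ so small that $\vartheta P\le H/4$. The symbol $o(\cdot)$ refers to the limit $T_0\to\infty$ with $T$ fixed, and $M$ denotes any quantity bounded by $C_T\log(S/\ep)$. Then $M=o(P)$. Since $S\le\diam\Omega$, also $\log(1/\ep)=o(H)$. By Lemma \ref{Lloc}, if $x\in\overline\Omega$ and $a_j$ is nearest to $x$, then
\begin{equation}\label{cube}
\fint_{B(x,S)}|w-\lambda_j|^3\le CP^3 .
\end{equation}

\emph{Step 1. An energy inequality.} Let $\lambda\le H/2$ and $\zeta=(\lambda-w)_+$. Let $\chi$ be Lipschitz, and suppose that $\phi=\chi^2\zeta$ equals a constant $\phi_0$ on $\partial\Omega$. Put $\cJ=\int_\Omega(h-\mu)$. Test \eqref{eq} with $\phi-\phi_0$, and use $h\ge H/2$ on $\{\zeta>0\}$. This gives
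\begin{equation}\label{cacc}
\frac12\int\chi^2(|\nabla\zeta|^2+H\zeta)\le\phi_0\cJ+\int\chi^2\zeta\mu+C\int|\nabla\chi|^2\zeta^2+C\int\chi^2|F|^2 .
\end{equation}

We take $\chi=(1-\delta/(TS))_+^2$ in one of two cases:
\[
\delta=|\cdot-x_0|,\quad V=(TS)^2;\qquad\text{or}\qquad\delta=d,\quad V=TS .
\]
Suppose that $\lambda_j\ge\lambda-M$ whenever $\delta(a_j)\le(T+2)S$. By Lemma \ref{Lsep}, at most $CHV$ cores meet $\{\chi>0\}$. Each contributes at most $M+C$ to the terms containing $\mu$ and $F$. Cover $\Omega\cap\{\chi>0\}$ by $CV/S^2$ discs of radius $S$. Then \eqref{cube} gives $\int_{\Omega\cap\{\chi>0\}}\zeta^3\le CVP^3$. Also, by Young's inequality,
\[
C|\nabla\chi|^2\zeta^2\le\frac H4\chi^2\zeta+\frac{C\zeta^3}{H(TS)^4}.
\]
We conclude that
\begin{equation}\label{cacc2}
\int\chi^2(|\nabla\zeta|^2+H\zeta)\le4\phi_0\cJ+\big(CT^{-4}+o(1)\big)HVP .
\end{equation}

\emph{Step 2. Proof of (a).} Suppose that (a) fails. Let $x_0$ attain the maximum defining $S$, and let $a_j$ be nearest to $x_0$. Take $\delta=|\cdot-x_0|$, and choose $\lambda$ as follows.
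\begin{itemize}
\item If $d(x_0)\le TS$, let $\lambda=0$. Then $-M\le\lambda_j\le\vartheta P$.
\item If $d(x_0)>TS$, let $\lambda=\lambda_j$. Some vortex lies within $S$ of $\partial\Omega$, so \eqref{M1} and \eqref{M2} give $-H\le\lambda\le\vartheta P+C\log(1/\ep)\le H/2$.
\end{itemize}
In both cases $\phi_0=0$, and Step 1 applies by Lemma \ref{Lmove}. Moreover $\bar w\le\lambda+\vartheta P+M$ on $B(x_0,S)\cap\Omega_\ell$.

Choose a disc $B\subset B(x_0,S/2)\cap\Omega_\ell$ of radius $cS$. It meets no core. Inequality \eqref{cacc2} controls $(\lambda-w)_+$ on $B$. The bound on $\bar w$ and Lemma \ref{Lloc} control $(w-\lambda)_+$. Therefore
\[
\fint_B|w-\lambda|\le\kappa P,\qquad\kappa=C(T^{-2}+\vartheta)+o(1).
\]
Interpolating with \eqref{cube} gives $\fint_B|w-\lambda|^2\le C\kappa^{1/2}P^2$. In $B$ we have
\[
-\dv(\beta\nabla w)+(w-\lambda)=H-\lambda\in[H/2,2H].
\]
For $\kappa\le1$, Caccioppoli's inequality yields $\|\nabla w\|_{L^2(B/2)}\le C\kappa^{1/4}P$. Testing the equation with a bump function on $B/2$ then gives $cP\le C\kappa^{1/4}P$. This is false for $T$ large, $\vartheta$ small and $T_0$ large. We fix $T$ and $\vartheta$ accordingly.

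\emph{Step 3. Proof of (b).} Apply Step 1 with $\delta=d$, with $\lambda=\phi_0=\vartheta P$, and with a larger constant $T'$ in place of $T$. Its hypothesis holds by (a) and \eqref{M1}.

Consider an inner normal segment of length $cS$ starting on $\partial\Omega$. Either $\zeta\ge\lambda/2$ along the whole segment, or $\zeta$ drops from $\lambda$ to $\lambda/2$ on it. So the left side of \eqref{cacc2} is at least $c\vartheta^2HSP$. The error term is $(CT'^{-3}+o(1))HSP$. For $T'$ and then $T_0$ large, we obtain $\cJ\ge cHS$.

Finally, use \eqref{cacc} with $\chi=1$ and $\lambda=0$. Together with \eqref{M2} it gives $\int w_-\le C\log(1/\ep)$. Since $\cJ=H|\Omega|-2\pi n-\int w$, this proves (b).
\end{proof}

\subsection{Proof of Proposition \ref{Psep}}
Separation was proved in Lemma \ref{Lsep}. Suppose that $n<N$, or that $d(a_i)\le2\ell$ for some $i$. By \eqref{M3} in the first case, and by Lemma \ref{Lsep} and \eqref{M1} in the second,
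\begin{equation}\label{low}
\bar w\le C+C\log(d/\ell)\qquad\text{on }\Omega_\ell .
\end{equation}
Lemma \ref{Lhole}(a) then forces $S\le T_0S_0$. Apply Lemma \ref{Lloc} with $r=T_0S_0$, where $\omega(r)\le C(\ell/\ep)^{4\alpha}$. Since $8\alpha<1$, we get for every $x\in\Omega$
\begin{equation}\label{unif}
\int_{B(x,\ell)\cap\Omega}|Z|\le C\ell,\qquad\int_{B(x,\ell)}|w-\bar w|\le C\ell^2 .
\end{equation}
Testing \eqref{eqZ} with $1-\psi$ gives
\[
D\le H|\Omega|-2\pi n=\int(H-\mu)\psi+\int p\psi w-\int Z\cdot\nabla\psi .
\]
By \eqref{psi}, \eqref{low} and \eqref{unif}, each of the three terms is at most $C/\ell$. Thus $D\le C\sqrt H$. This contradicts \eqref{range} once $K>C$. \qed

\section{Subcritical currents and the cores}\label{S5}

We now know that $n=N$. Lemma \ref{Lhole}(b) gives
\begin{equation}\label{small}
\ep H\max\{S,S_0\}\le C\big(\ep D+\ep\log(1/\ep)+(\ep/\ell)^{1-2\alpha}\big),
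\end{equation}
and the right side is as small as we wish. This is where the bound $D\le k/\ep$ is used.

\subsection{The modulus away from the cores}
\begin{lemma}\label{Lreg}
Let $x\in\overline\Omega$ and $s=\min_j|x-a_j|\ge\ep$. If $\ep\omega(s)/s$ is small enough, then $1-\rho\le C\ep\omega(s)/s$ near $x$.
\end{lemma}

\begin{proof}
The smallness assumption ensures that no core meets $B(x,s/2)$. If $x$ is near $\partial\Omega$, flatten the boundary conformally, treating $Q$ as a one-form. Then reflect $\rho$ evenly and $w$ oddly. In all cases we arrive at the following situation on a disc $B_{s'}$, with radius $s'$ comparable to $s$ and with $x$ at the center $0$. We have $\dv(\rho^2Q)=0$, and
\begin{equation}\label{VI}
\int\nabla\rho\cdot\nabla\xi+\rho\xi\Big(|Q|^2-\varkappa\,\frac{1-\rho^2}{\ep^2}\Big)\ge0
\end{equation}
for all compactly supported $\xi$ with $1-\eta\le\rho+\xi\le1$. The weight $\varkappa$ is Lipschitz and comparable to $1$, with bounds depending only on $\Omega$.

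For a constant vector $q$, let $\rho_q=(1-\ep^2|q|^2/\varkappa(0))^{1/2}$ and
\[
\cX(r,q)=\fint_{B_r}\ep^2|Q-q|^2+(\rho-\rho_q)^2 .
\]
By Lemma \ref{Lloc}, the $L^4$ average of $h$ on $B(x,s)\cap\Omega$ is at most $C\omega(1)\le C\omega(s)/s^2$. So the same lemma gives, with $\delta=C\ep\omega(s)/s$,
\[
\cX(s',0)\le\delta^2,\qquad\ep^2r^2\fint_{B_r}|\curl Q|^2\le\frac r{s'}\,\delta^2\quad(r\le s').
\]
In the rest of the proof, the constants depend only on $\Omega$.

Suppose that $\ep^2|q|^2\le\delta$ and $\cX=\cX(r,q)\le C\delta^2$. For small $\delta$ we have $\rho_q\ge1-\eta$, so $y=\rho-\rho_q$ satisfies $|y|\le\eta$. The bracket in \eqref{VI} equals
\[
|Q|^2-|q|^2+\varkappa\,\frac{\rho^2-\rho_q^2}{\ep^2}+\Big(1-\frac\varkappa{\varkappa(0)}\Big)|q|^2 .
\]
Take $\xi=-\chi^2y$, with $\chi$ a cutoff between $B_{r/2}$ and $B_r$. Young's inequality gives
\begin{equation}\label{ex1}
\fint_{B_{r/2}}y^2\le C\Big(\frac{\ep^2}{r^2}+\eta+\delta\Big)\cX+Cr^2\delta^2 .
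\end{equation}

Next, $\dv Q=\dv W$, where $W=(1-\rho^2/\rho_q^2)Q$ satisfies $|W|\le C\eta|Q-q|+C|q||y|$. Solve two Dirichlet problems on $B_r$ to remove the divergence and the curl of $Q$. This leaves a harmonic field $Q_0$ with
\begin{equation}\label{ex2}
\ep^2\fint_{B_r}|Q-Q_0|^2\le C(\eta+\delta)\cX+C\frac r{s'}\delta^2 .
\end{equation}
Put $q'=Q_0(0)$. Then
\[
\ep^2|q'-q|^2\le C\Big(\cX+\frac r{s'}\delta^2\Big),\qquad(\rho_{q'}-\rho_q)^2\le C\delta\ep^2|q'-q|^2 .
\]
Combine these bounds with \eqref{ex1}, \eqref{ex2} and the interior estimate for $Q_0$. For $0<t\le1/4$ we find
\[
\cX(tr,q')\le C\Big[t^2+t^{-2}\Big(\eta+\delta+\frac{\ep^2}{r^2}\Big)\Big]\cX(r,q)+Ct^{-2}\frac r{s'}\delta^2 .
\]

Choose $t$ small, and then $\eta$ and $\delta$ small and $T_1$ large. The factor in front of $\cX(r,q)$ is then at most $\frac12$ for $r\ge T_1\ep$. Iterate from $q_0=0$. As long as $t^{j-1}s'\ge T_1\ep$, we obtain
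\[
\cX(t^js',q_j)\le C2^{-j}\delta^2,\qquad\ep|q_j|\le C\delta\le\sqrt\delta .
\]
Thus $\cX(r,0)\le C\delta^2$ at a radius $r$ comparable to $\ep$.

By Meyers' estimate \cite{Me} for $w$, the $L^m$ average of $\ep|Q|$ on $B_{r/2}$ is at most $C\delta$, for some $m>2$. The functions $\xi=\chi^2(1-\rho-\lambda)_+$ with $\lambda\ge0$ are admissible in \eqref{VI}. They give De Giorgi's inequalities for $1-\rho$, as for a subsolution of $-\Delta(1-\rho)\le|Q|^2$. The local maximum principle yields $1-\rho\le C\delta$ on $B_{r/4}$.
\end{proof}

For $\ep\le s\le S$ we have
\[
\ep\omega(s)/s\le(\ep/s)^{1-\alpha}+2\ep H\max\{S,S_0\}.
\]
So by \eqref{small} there is a constant $R_1\ge2R$ such that
\begin{equation}\label{far}
\rho\ge1-\eta/2\qquad\text{outside }\textstyle\bigcup_jB(a_j,R_1\ep).
\end{equation}
There the lower constraint on $\rho$ is inactive. The upper constraint is no restriction, since truncation at $1$ lowers the energy. Hence $-\nabla_A^2u=\ep^{-2}u(1-|u|^2)$ in that region.

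\subsection{Proof of Proposition \ref{Pcore}}
We use the following consequence of Lemma \ref{Lmod}(ii),(iii) and Proposition \ref{Psep}.

\smallskip\noindent
\emph{Replacement principle.} Let $B=B(a_i,s\ep)$, with $3\sigma\le s\ep\le s_0/2$, and let $|b-a_i|\le\sigma$. Suppose that $u'=u$ outside $B$, that $(u',A)$ is tame at $b$, and that $|u'|\ge1-\eta$ on $B\setminus B_b$. Then $\int_Be_{GL}(u,A)\le\int_Be_{GL}(u',A)$.
\smallskip

Indeed, $(u',A)$ defines a state that agrees with the minimizer outside $B$ and has the same $w$.

By \eqref{far}, it suffices to prove the assertions of the proposition in each disc $B(a_i,R_2\ep)$, where $R_2=R_1+4R$. Take any sequence of parameters with $\ell,\ \ep/\ell,\ \ep D\to0$, and any choice of index $i$. We show that the assertions hold eventually along a subsequence. Rescale by $\ep$ about $a_i$, and write $B_s=B(0,s)$ and $\mathcal A_s=B_{2s}\setminus B_s$.

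\emph{Step 1. The limit at infinity.} We have $\ep^2\omega(1)\le(\ep/\ell)^2\omega(\ell)\to0$. So by Lemma \ref{Lloc} the rescaled magnetic field tends to zero in $L^4_{loc}$. In a suitable gauge, $A\to0$ in $W^{1,4}_{loc}$. By the same lemma, $u\rightharpoonup u_\infty$ in $H^1_{loc}(\R^2)$, with $E(u_\infty;B_s)\le Cs^{2\alpha}$ for $s\ge R$. Outside $\overline B_{R_1}$, the maps $u$ are locally bounded in $W^{2,4}$, and the convergence is locally $C^1$.

In that exterior region write $u_\infty=\rho e^{i(\theta+\phi)}$. Lemma \ref{Lreg} gives $1-\rho\le C|y|^{\alpha-1}$. The field $\rho^2\nabla(\theta+\phi)$ is a limit of the rescaled fields $\nabla^\perp w$. So it is divergence free and has zero flux through circles. Hence
\[
\Delta\phi=\dv W,\qquad W=(1-\rho^2)\nabla(\theta+\phi),\qquad\|W\|_{L^2(\mathcal A_s)}\le Cs^{2\alpha-1}.
\]
In particular $W\in L^2$. Extend it by zero, and solve $\Delta\phi_1=\dv W$ with $\nabla\phi_1\in L^2(\R^2)$. The function $\phi-\phi_1$ is harmonic in the exterior region, grows sublinearly and has zero flux. So $\nabla\phi$ is square integrable at infinity. Testing the equation for $\rho$ with $\chi^2(1-\rho)$, for a cutoff $\chi$ around $\mathcal A_s$, now shows that
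\begin{equation}\label{tail}
\int_{\mathcal A_s}|\nabla\phi|^2+|\nabla\rho|^2+(1-\rho)^2\to0\qquad\text{as }s\to\infty .
\end{equation}
The same holds for $U$.

\emph{Step 2. Identification of the limit.} Let $c_s$ be the mean of $\phi$ on $\mathcal A_s$. Interpolate modulus and phase between $u_\infty$ and $e^{ic_s}U$ across $\mathcal A_s$, in either order. By \eqref{tail}, the interpolations have energy $\pi\log2+o_s(1)$ on $\mathcal A_s$, as do $u_\infty$ and $U$.

Glue $e^{ic_s}U$ inside to $u$ outside in this way. The result is eventually tame at $a_i$, and its modulus is at least $1-\eta$ on $B_{2s}\setminus B_R$. The replacement principle gives
\[
E(u_\infty;B_{2s})\le E(U;B_{2s})+o_s(1).
\]
Now let $v$ agree with $u_\infty$ outside a compact set. Glue $v$ inside to $e^{ic_s}U$ outside. Since $U$ is minimizing, $E(U;B_{2s})\le E(v;B_{2s})+o_s(1)$. Letting $s\to\infty$, we see that $u_\infty$ minimizes $E$ on every disc. It has degree one at infinity, so the classification gives $u_\infty=e^{ic}U(\cdot-z)$. Since $|u_\infty|\ge1-\eta$ outside $B_R$, we have $|z|\le R$.

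\emph{Step 3. Convergence in $C^1$.} Let $v$ be any minimizer of $\int_{B_{R_2}}e_{GL}(\cdot,A)$ with $v=u$ on $\partial B_{R_2}$ and no other constraint. Then $|v|\le1$, and $v$ is bounded in $W^{2,4}(B_{R_2})$. Any $C^1$ limit of such minimizers, extended by $u_\infty$, minimizes $E$ on every disc. By the classification it equals $u_\infty$.

Hence $(v,A)$ is eventually tame at $b_i=a_i+\ep z$, and $|v|>1-\eta/2$ on $B_{R_2}\setminus B(z,R)$. By the replacement principle, $u$ is itself one of these minimizers. Therefore $u\to e^{ic}U(\cdot-z)$ in $C^1(\overline B_{R_2})$, and all the assertions follow. \qed

\section{Proof of Theorem \ref{T2}}\label{S6}

Constants now depend on $\Omega$, $c_0$ and $R_0$. Put $h=\curl A$ and $w=H-h$. Recall from \cite[Ch.~3]{SS} that $|u|\le1$, that $\nabla^\perp w=(iu,\nabla_Au)$ with $w=0$ on $\partial\Omega$, and that the tensor
\[
T_{jk}=(\partial_j^Au,\partial_k^Au)-\Big(e_{GL}(u,A)-\frac{h^2}2\Big)\delta_{jk}
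\]
is divergence free.

\emph{Step 1. The upper bound.} We have $\|h\|_\infty\le H+C\|\nabla_Au\|_\infty$. Elliptic estimates in a local Coulomb gauge, on discs of radius $(\ep^{-2}+\|h\|_\infty)^{-1/2}$, give $\|\nabla_Au\|_\infty\le C(\ep^{-1}+\|h\|_\infty^{1/2})$. Hence $|\nabla w|\le|\nabla_Au|\le C/\ep$.

Take $\sigma=R_0\ep$, and extend $Q=\nabla\arg u-A$ to the discs $B(z_i,\sigma)$ as in Lemma \ref{Lmod}(iii). Let $\beta=|u|^{-2}$ outside these discs and $\beta=1$ inside. Then \eqref{eq} holds with $\mu=\sum\mu_{z_i}$ and $1\le\beta\le4$. The field $F$ is supported in the discs and is bounded in $L^2$ on each. With $\nu$ the outer normal,
\[
D=\cJ+\int_\Omega w,\qquad\cJ=\int_\Omega(h-\mu)=-\int_{\partial\Omega}\beta\,\partial_\nu w .
\]
Therefore $D\le C/\ep$.

\emph{Step 2. A barrier.} Let $r=c_0\ell/8$ and $\Omega'=\overline\Omega\setminus\bigcup_iB(z_i,r)$. We claim that, for a large constant $M$ and for small $\ell$ and $\ep/\ell$,
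\begin{equation}\label{barrier}
w\ge-M(1+d/\ell)\qquad\text{on }\Omega'.
\end{equation}
Suppose that this fails, for a fixed $M\ge1$, along a sequence with $\ell,\ep/\ell\to0$. Let $x$ minimize $w+Md/\ell$ on $\Omega'$. Then $w(x)<-M$. In the strip $\{d<4r\}$, the function $w_-$ is a subsolution, is bounded by $2|w(x)|$, and vanishes on $\partial\Omega$. The boundary H\"older estimate gives $d(x)\ge c\ell$.

If $x\in B(z_i,2r)$ for some $i$, let $\cB=B(z_i,4r)$. Otherwise let $\cB=B(x,c\ell)\subset\Omega'$. Write $w=w_0+w_1$ in $\cB$, where
\[
w_1\in H^1_0(\cB),\qquad-\dv(\beta\nabla w_1+F)+w_1=-\mu .
\]
In the variable $y=(\,\cdot-x)/\ell$, the function $w_1$ is bounded in $W^{1,3/2}$ \cite{LSW}, and is locally bounded away from $z_i$.

The function $v=w_0-w(x)+CM$ is nonnegative on $\partial\cB$ and satisfies
\[
-\dv(\beta\nabla v)+v=h(x)+CM>0,\qquad v(x)\le CM .
\]
Hence $v\ge0$ and $1\le\ell^2h(x)\le CM$. By Harnack's inequality, $v$ is locally bounded. So, away from $z_i$, the rescaled $w-w(x)$ is locally bounded in a H\"older space and in $W^{1,m}$ for some $m>2$.

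Let $\rho=|u|$, and let $\chi$ be a cutoff in $\cB$ that vanishes near $z_i$. The equation for $\rho$ gives
\[
\int\chi^2\Big(|\nabla\rho|^2+\frac{(1-\rho)^2}{\ep^2}\Big)\le C\int\chi^2(1-\rho)|Q|^2+C\int|\nabla\chi|^2(1-\rho)^2 .
\]
The right side is bounded, so $\rho\to1$ in measure after rescaling. Then, by the $W^{1,m}$ bound, both sides tend to zero. Along a subsequence, $\ell^2h(x)\to\tau\ge1$ and $w-w(x)\to W$. Away from the limit $z$ of the rescaled $z_i$, the convergence is locally uniform and strong in $H^1_{loc}$. The limit satisfies $-\Delta W=\tau-2\pi\delta_z$ in the first case, and $-\Delta W=\tau$ in the second.

The exterior disc condition gives $d(x+\ell y)\le d(x)+\ell\,\mathbf e\cdot y+O(\ell^2)$ for a unit vector $\mathbf e$. Therefore $W+M\mathbf e\cdot y\ge0$ on the limit of $\cB\cap\Omega'$, with equality at $y=0$. In the second case this contradicts strict superharmonicity.

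In the first case, write $W=\log|y-z|+W_0$. The function $\Psi=W_0+M\mathbf e\cdot y$ satisfies $-\Delta\Psi=\tau$, $\Psi\ge-C$ and $\Psi(0)\le C$, with $C$ independent of $M$. Hence $\tau\le C$ and $|\nabla\Psi(z)|\le C$.

On the other hand, the rescaled tensor $T-\frac12h(x)^2I$ converges in $L^1$ on annuli about $z$ to
\[
-\nabla W\otimes\nabla W+\big(\tfrac12|\nabla W|^2-\tau W\big)I .
\]
So this limit has zero flux through circles about $z$. Shrinking the circles gives $\nabla W_0(z)=0$. Thus $M=|\nabla\Psi(z)|\le C$, which proves \eqref{barrier} for large $M$.

\emph{Step 3. The lower bound.} Use the decomposition $w=w_0+w_1$ in each disc $B(z_i,4r)$. By \eqref{barrier} and the minimum principle, $w_0\ge-C/\ell$. Also $\int|w_1|\le C\ell^2$. There are at most $C\ell^{-2}$ discs, so $\int_\Omega w\ge-C/\ell$.

Finally apply \eqref{cacc} with $\lambda=1$ and $\chi=(1-d/r)_+$. No core meets the support of $\chi$, and $\zeta\le C$ there by \eqref{barrier}. Hence $\cJ\ge-C/\ell$, and $D\ge-C\sqrt H$. \qed

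\end{document}
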